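\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{DEF}[equation]{Definition}
\newtheorem{exa}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\lam}{\lambda}
\newcommand{\Rx}{R^{\times}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\centerline{\bf GRADED-SIMPLE LIE ALGEBRAS OF FINITE GROWTH}
\centerline{\bf WITH AN INVARIANT FORM}
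\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1cm}\noindent ABSTRACT. Complex $\bZ^n$-graded simple Lie
algebras of finite growth have been classified only for $n=1$. We
solve this problem, for every $n$, for the algebras which have an
invariant form of degree zero and whose degree zero part does not act
locally nilpotently. They are exactly the centreless cores of extended
affine Lie algebras, so each is a multiloop algebra or a special linear
algebra over a quantum torus. More strongly, a graded-simple Lie algebra
with these two properties is either such a core or contains a free Lie
algebra on two generators. No bound on multiplicities, finite
generation, diagonalizability or integrability is assumed.

\setcounter{section}{-1}
\section{Introduction}

In 1968, V. Kac [K1] found the affine Lie algebras while classifying a
class of $\bZ$-graded simple Lie algebras of finite growth. O. Mathieu
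[M1] completed the classification in 1992. The list consists of the
finite dimensional simple algebras, their loop algebras, the algebras
of Cartan type and the Witt algebra. The corresponding problem for
$\bZ^n$-gradings with $n\geq2$ is open (see the introduction of [AM]).
K. Iohara and O. Mathieu [IM] settled the case in which every
homogeneous component has dimension exactly one, and Mathieu [M2] has
treated the algebras satisfying a Noetherian condition.

We consider the problem for Lie algebras with a nondegenerate invariant
form of degree zero. For $n=1$ this is the part of the list which leads
to the affine Lie algebras. For larger $n$, examples come from
{\it extended affine Lie algebras} (EALAs). The axioms of an EALA
[AABGP] do not mention growth. They require instead that a Cartan
subalgebra act diagonally and that nonisotropic root vectors act
locally nilpotently. The question is whether finite growth forces these
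two properties, or whether it leaves room for further algebras.

Let us describe the algebras which occur. Take a finite dimensional
simple Lie algebra $\mathfrak s$ with commuting automorphisms
$\sigma_1,\ldots,\sigma_\nu$, where $\sigma_i^{m_i}=1$. Extend $\sigma_i$ to
$$\mathfrak s\otimes\bC[z_1^{\pm1},\ldots,z_\nu^{\pm1}]$$
so that it multiplies $z_i$ by a primitive $m_i$-th root of unity and
fixes the other variables. The common fixed points form a
{\it multiloop algebra}. Next, let $\bC_q$ be a {\it quantum torus},
with invertible generators $z_i$ and relations $z_iz_j=q_{ij}z_jz_i$.
The derived algebra of $gl_r(\bC_q)$, $r\geq2$, is denoted by
$sl_r(\bC_q)$ [BGK]. The centreless core of any EALA has one of these
two forms [N1], [ABFP].

Let $\cG$ be a $\bZ^n$-graded simple Lie algebra with finite
dimensional components and a form as above. Suppose that $\cG$ has a
{\it real root}, which means that its degree zero part does not act
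locally nilpotently. We prove that {\it either $\cG$ is the centreless
core of an EALA, and its components have bounded dimension, or $\cG$
contains a free Lie algebra on two generators} (Theorem \ref{main}).
The problem remains open for algebras without such a form or without
real roots, and the conclusion is false for both classes.

The idea of the proof comes from the paper [ABY] of S. Azam, S. Berman
and M. Yousofzadeh. They observe that a fixed point subalgebra inherits
a nondegenerate form and a root decomposition, and they apply this to
automorphisms defined by characters of the root lattice. In [ABY] the
algebra is an EALA from the start, and its axioms are passed down to
the fixed points. We go in the other direction. The characters which
are trivial on one root fix a $\bZ$-graded subalgebra, and we recover
the axioms for the whole algebra from these subalgebras and their
forms. The same subalgebras, without a form, are used in [IM].
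We also rely on a criterion for free subalgebras due to Mathieu [M1]
and to N. Andruskiewitsch and Mathieu [AM], who used it to prove a
similar alternative for finitely generated $\bZ$-graded simple Lie
algebras with root lattice of rank one.

Section 1 fixes the terminology and states the results which we quote.

Section 2 contains the proofs. Integrability of nonisotropic roots is
obtained in Proposition \ref{integrable}. The main difficulty is that
the Cartan subalgebra need not act diagonally, so that a real root may
be isotropic. This is dealt with by a trace computation in Proposition
\ref{square}. We then decompose algebras without abelian graded ideals
(Theorem \ref{sum}) and deduce the classification. We also find that
the local nilpotency axiom of an EALA is equivalent to nonisotropic
roots having multiplicity one (Corollary \ref{axiom}).

Section 3 gives examples which show that the hypotheses are needed.

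\section{Terminology and prerequisites}

All algebras are over $\bC$, and $\Lambda=\bZ^n$. A {\it free
subalgebra} always means a free Lie algebra on two generators.

\begin{DEF}
A {\it graded Lie algebra} is a $\Lambda$-graded Lie algebra
$\cG=\bigoplus_{\lam\in\Lambda}\cG^\lam$ with all $\cG^\lam$ finite
dimensional. It is {\it graded-simple} if it is not abelian and has no
graded ideals other than $0$ and $\cG$. It has {\it finite growth} if
$\dim\cG^\lam$ is bounded by a polynomial in $|\lam|$. It is
{\it quadratic} if it is equipped with a nondegenerate invariant
symmetric bilinear form such that $(\cG^\lam,\cG^\mu)=0$ whenever
$\lam+\mu\neq0$.
\end{DEF}

Let $\cG$ be a quadratic graded Lie algebra. Fix a Cartan subalgebra
$\cH$ of $\cG^0$, that is, a nilpotent self-normalizing subalgebra.
For $\al=(\bar\al,\lam)\in\cH^*\times\Lambda$, let $\cG_\al$ be the
{\it generalized} weight space of $\cH$ in $\cG^\lam$ of weight
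$\bar\al$. Put $R=\{\al\mid\cG_\al\neq0\}$, and let $Q$ be the group
generated by $R$. Then $Q$ is torsion free,
$$\cG=\bigoplus_{\al\in R}\cG_\al,\qquad
[\cG_\al,\cG_\be]\subseteq\cG_{\al+\be},\qquad\cG_0=\cH,$$
and every graded ideal is $Q$-graded. As in [AM], a root $\al$ is
called {\it real} if $\bar\al\neq0$. There is a real root if and only
if $\ad x$ fails to be locally nilpotent for some $x\in\cG^0$.

By invariance, $(\cG_\al,\cG_\be)=0$ unless $\al+\be=0$. So $R=-R$ and
the form is nondegenerate on $\cH$. For $\al,\be\in Q$ define
$t_\al\in\cH$ by $(t_\al,h)=\bar\al(h)$ for all $h\in\cH$, and set
$$T_\al=\ad t_\al,\qquad(\al,\be)=(t_\al,t_\be).$$
Since $\bar\al$ vanishes on $[\cH,\cH]$, the element $t_\al$ is central
in $\cH$. Thus $T_\al$ commutes with $\ad\cH$. It is additive in $\al$,
and its only eigenvalue on $\cG_\be$ is $(\al,\be)$. Also
\begin{equation}\label{pairing}
\bar\ga([x,y])=(T_\ga x,y)\qquad(x\in\cG_\al,\ y\in\cG_{-\al},\ \ga\in Q).
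\end{equation}
Let $\al\in R$. By Lie's theorem $\cH$ has a common eigenvector
$x_\al\in\cG_\al$. Choose $y_\al\in\cG_{-\al}$ with $(x_\al,y_\al)=1$.
Then $(h,[x_\al,y_\al])=\bar\al(h)$ for $h\in\cH$, and so
\begin{equation}\label{pair}
[h,x_\al]=\bar\al(h)x_\al\quad(h\in\cH),\qquad[x_\al,y_\al]=t_\al.
\end{equation}
The sets of {\it nonisotropic} and {\it isotropic} roots are
$$\Rx=\{\al\in R\mid(\al,\al)\neq0\},\qquad R^0=R\setminus\Rx.$$

Growth enters our arguments only through the next result. It is
[AM, Lemmas 5.3 and 5.6], and rests on [M1, Lemma 7.9]. Simplicity is
not assumed in it.

\begin{thm}\label{mathieu}
Let $\fg=\bigoplus_{j\in\bZ}\fg_j$ be a $\bZ$-graded Lie algebra with
finite dimensional components and with $\fg_0$ nilpotent. Let
$0\neq\xi\in\fg_0^*$ be such that $\ad h-j\xi(h)$ is nilpotent on
$\fg_j$ for all $h\in\fg_0$ and $j\in\bZ$. If the pairing
$(x,y)\mapsto\xi([x,y])$ on $\fg_1\times\fg_{-1}$ has rank at least
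two, then $\fg$ contains a free subalgebra.
\end{thm}

We also need a theorem of A. N. Grishkov [G].

\begin{thm}\label{grishkov}
Let $c$ be an element of a complex Lie algebra $\fg$ with
$(\ad c)^2=0$. Then the ideal generated by $c$ is locally nilpotent.
\end{thm}

For convenience we recall why this holds. By a theorem of
E. Zelmanov [Z], finitely many elements $c'$ with $(\ad c')^2=0$
generate a nilpotent Lie algebra. In $\fg[[\varepsilon]]$, the element
$\prod_{i=1}^k(\exp(\varepsilon\ad y_i)-1)c$ is a finite sum of such
elements, and it equals $\varepsilon^k\ad y_1\cdots\ad y_k(c)$ modulo
$\varepsilon^{k+1}$. So any finite set of elements
$\ad y_1\cdots\ad y_k(c)$ generates a nilpotent Lie algebra.

Lie tori were introduced by Y. Yoshii. We use the definition in [N1]
and [ABFP].

\begin{DEF}\label{torus}
Let $\Delta$ be an irreducible finite root system, containing $0$ and
possibly nonreduced, with root lattice $Q(\Delta)$. Let $\Gamma$ be a
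free abelian group of finite rank. A {\it Lie torus} is a
$Q(\Delta)\times\Gamma$-graded Lie algebra
$\cL=\bigoplus\cL_{\xi,\ga}$ satisfying the following axioms, in which
$\cL_\xi=\bigoplus_\ga\cL_{\xi,\ga}$.

\smallskip
\noindent(LT1) $\cL_\xi=0$ for $\xi\notin\Delta$.

\noindent(LT2) $\cL_{\xi,0}\neq0$ for every nonzero indivisible
$\xi\in\Delta$. If $\xi\neq0$ and $\cL_{\xi,\ga}\neq0$, then
$\cL_{\xi,\ga}=\bC e$ and $\cL_{-\xi,-\ga}=\bC f$, where $[e,f]$ acts
on each $\cL_\eta$ as the scalar $\langle\eta,\xi^\vee\rangle$.

\noindent(LT3) The spaces $\cL_\xi$ with $\xi\neq0$ generate $\cL$.

\noindent(LT4) The elements $\ga$ with $\cL_{\xi,\ga}\neq0$ for some
$\xi$ generate $\Gamma$.

\smallskip
\noindent We call a $\Lambda$-grading of $\cL$ {\it admissible} if it
is induced by a homomorphism $Q(\Delta)\times\Gamma\to\Lambda$ which is
injective on $\Gamma$.
\end{DEF}

Centreless Lie tori are precisely the centreless cores of EALAs [Y2],
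[N2]. We collect the other known facts which we use.

\begin{thm}\label{known}
Let $\cL$ be a centreless Lie torus.

{\rm(i)} The subalgebra $\cL_{0,0}$ is finite dimensional and acts
diagonally, and its distinct weight spaces are the nonzero $\cL_\xi$
{\rm[ABFP, Proposition 1.2.2]}.

{\rm(ii)} With its $\Gamma$-grading, $\cL$ is graded-simple and
quadratic, and the dimensions of the $\cL_{\xi,\ga}$ are bounded
{\rm[Y1], [Y2], [N1]}.

{\rm(iii)} $\cL$ is isomorphic to a multiloop algebra or to some
$sl_r(\bC_q)$, in $\operatorname{rank}\Gamma$ variables
{\rm[N1], [ABFP]}.
\end{thm}

\begin{lem}\label{converse}
A centreless Lie torus with an admissible grading is quadratic and
graded-simple, has a real root, and has components of bounded
dimension.
\end{lem}

\begin{proof}
For each $\lam\in\Lambda$ and $\xi\in\Delta$, at most one pair
$(\xi,\ga)$ has degree $\lam$. So the dimensions are bounded. For the
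same reason, the weight spaces of $\cL_{0,0}$ in each component are
among the $\cL_{\xi,\ga}$. Hence a $\Lambda$-graded ideal is
$\Gamma$-graded, and is therefore $0$ or $\cL$. By invariance, the form
pairs $\cL_{\xi,\ga}$ only with $\cL_{-\xi,-\ga}$. Finally,
$\cL_{0,0}$ has degree zero and has a nonzero weight.
\end{proof}

\section{Fixed point subalgebras and growth}

Throughout this section $\cG$ is a quadratic graded Lie algebra, not
necessarily graded-simple.

A character $\phi:Q\to\bC^\times$ defines an automorphism of $\cG$
which acts on $\cG_\al$ as $\phi(\al)$. It fixes $\cH$ and preserves
the form (compare [ABY, Section 3]). Let $0\neq\be\in R$. Since
characters separate the points of $Q/\bZ\be$, the automorphisms with
$\phi(\be)=1$ have the fixed point subalgebra
$$\cG(\be)=\bigoplus_{j\in\bZ}\cG_{j\be}.$$
The form is nondegenerate on $\cG(\be)$. So $\cG(\be)$ is again a
quadratic graded Lie algebra, with the same $\cH$ and the same $t_\be$.

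We say that $\cG$ is {\it subexponential on lines} if
$\limsup_{j\to\infty}(\dim\cG^{j\lam})^{1/j}\leq1$ for each
$\lam\in\Lambda$. We shall work with the following condition.

\smallskip
(M)\quad For every $\al\in R$, the operator $T_\al$ has rank at most
one on $\cG_\al$.

\begin{lem}\label{growth}
If $\cG$ has no free subalgebra, or is subexponential on lines, then
{\rm(M)} holds.
\end{lem}

\begin{proof}
Suppose that (M) fails for $\al=(\bar\al,\lam)$. Then $\bar\al\neq0$.
By \eqref{pairing} and Theorem \ref{mathieu}, $\cG(\al)$ contains a
free subalgebra. Its two generators lie in
$\sum_{|j|\leq d}\cG^{j\lam}$ for some $d$, so the dimension of
$\sum_{|j|\leq dN}\cG^{j\lam}$ grows exponentially with $N$. This
contradicts either hypothesis.
\end{proof}

{\it Until the end of the proof of Theorem \ref{sum} we assume
{\rm(M)}.} We begin with the nonisotropic roots.

\begin{lem}\label{reduced}
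If $\al\in\Rx$, then $\dim\cG_\al=1$ and $2\al\notin R$.
\end{lem}

\begin{proof}
The first assertion holds because $T_\al$ is invertible on $\cG_\al$.
For the second we work in $\cG(\al)$, and scale the form so that
$(\al,\al)=1$. We have $\dim\cG_{j\al}\leq1$ for $j\neq0$, and
$t=t_\al$ acts on $\cG_{j\al}$ as the scalar $j$.

Suppose that $2\al\in R$. Put $e=x_\al$, $f=y_\al$, $u_0=x_{2\al}$ and
$v=y_{2\al}$, so that $[e,f]=t$ and $[u_0,v]=2t$. The element
$[f,u_0]\in\bC e$ is orthogonal to $f$, by invariance. So $[f,u_0]=0$,
and in the same way $[e,v]=0$. Set $u_k=(\ad e)^ku_0$. From
$[f,u_{k+1}]=-(k+2)u_k+[e,[f,u_k]]$ we get
$$[f,u_1]=-2u_0,\qquad[f,u_2]=-5u_1,\qquad[f,u_3]=-9u_2.$$
In particular $u_1$, $u_2$ and $[f,u_3]$ are nonzero. Now let
$w=[u_0,u_1]$. Then $[f,w]=0$. Also $[v,u_1]=[e,-2t]=2e$, and so
$$[v,w]=[-2t,u_1]+[u_0,2e]=-8u_1\neq0.$$
Thus $w\neq0$, and $\ad f$ kills $w$ but not $u_3$. Both lie in
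$\cG_{5\al}$, which has dimension at most one. This is a contradiction.
\end{proof}

For $\al\neq0$, the {\it $\al$-string} through a root $\be$ is the
maximal set of consecutive roots $\be+k\al$ which contains $\be$.
For $\al\in\Rx$ and $\be\in Q$ set
$$h_\al=\frac{2t_\al}{(\al,\al)},\qquad
s_\al(\be)=\be-\bar\be(h_\al)\al.$$

\begin{pro}\label{integrable}
{\rm(i)} If $\al\in\Rx$, every $\al$-string has at most six elements.
In particular $(\ad x)^6=0$ for $x\in\cG_\al$.

{\rm(ii)} If $\al\in\Rx$, then $\ad h_\al$ is diagonalizable with
eigenvalues in $\bZ\cap[-5,5]$, and $s_\al(R)=R$.

{\rm(iii)} $(R^0,R)=0$.
\end{pro}

\begin{proof}
(i) First note that for $\mu,\nu\in R$,
\begin{equation}\label{orth}
\mu+\nu\notin R\ \hbox{ and }\ \mu-\nu\notin R\quad\Longrightarrow\quad
(\mu,\nu)=0.
\end{equation}
Indeed, in this case $x_\nu$ and $y_\nu$ centralize $\cG_\mu$, and
hence so does $t_\nu$.

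Suppose that $\ga-\al$, $\ga$ and $\ga+\al$ are roots and that
$(\ga,\ga)\neq0$. The sum and difference of $\ga+\al$ and $\ga-\al$ are
$2\ga$ and $2\al$. By Lemma \ref{reduced} neither is a root. So
\eqref{orth} gives $(\ga,\ga)=(\al,\al)$. Therefore every element $\ga$
of an $\al$-string, other than its endpoints, satisfies
$(\ga,\ga)\in\{0,(\al,\al)\}$. Since $(\be+k\al,\be+k\al)$ is a
polynomial of degree two in $k$, there are at most four such elements.

(ii) The elements $x_\al$, $h_\al$, $y_\al$ span a copy of $sl_2$. By
(i), the sum of the root spaces along an $\al$-string is a finite
dimensional module for it, on which $h_\al$ has at most six
eigenvalues. The assertions follow from the representation theory of
$sl_2$.

(iii) We adapt the argument of [AABGP, Chapter I]. Suppose that
$\de\in R^0$, $\be\in R$ and $(\de,\be)\neq0$. On the sum of the root
spaces along the $\de$-string through $\be$, the operator
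$T_\de=[\ad x_\de,\ad y_\de]$ is a commutator whose only eigenvalue is
$(\de,\be)$. Taking traces shows that the string is infinite. By (ii),
$$\bar\de(h_{\be+k\de})=\frac{2(\de,\be)}{(\be,\be)+2k(\de,\be)}$$
is then a nonzero integer for infinitely many $k$, which is impossible.
\end{proof}

We turn to the isotropic roots. Put $Q^0=\{\de\in Q\mid(\de,Q)=0\}$.
This is a subgroup of $Q$, and $R^0=R\cap Q^0$. If $\cH$ acted
diagonally, we would have $T_\al=0$ for $\al\in R^0$. In general this
is false (Example \ref{cotangent}), and our aim is to prove that
$T_\al^2=0$. Three lemmas are needed.

\begin{lem}\label{nilp}
{\rm(i)} Let $\ga\in Q^0$. Then $T_\ga\cG_\de=0$ for $\de\in\Rx$, and
$T_\ga T_\de\cG_\de=0$ for $\de\in Q^0$.

{\rm(ii)} If $\be\in R^0$, then $T_\be^5=0$.
\end{lem}

\begin{proof}
(i) The spaces $\cG_\de$ in the first case and $T_\de\cG_\de$ in the
second are $\cH$-modules of dimension at most one. On them $T_\ga$ acts
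as $(\ga,\de)=0$.

(ii) Put $X=\ad x_\be$ and $Y=\ad y_\be$. By \eqref{pair}, $X$ commutes
with $T_\ga$ for all $\ga\in Q$. So for $\de\in R^0$,
$$XT_\be^2=T_\be T_{\be+\de}X-XT_\be T_\de,$$
and both terms on the right kill $\cG_\de$, by (i). For $\de\in\Rx$,
$T_\be$ itself kills $\cG_\de$. Thus $XT_\be^2=T_\be^2X=0$, and
$T_\be^5=T_\be^2(XY-YX)T_\be^2=0$.
\end{proof}

\begin{lem}\label{abelian}
If $\al\in R$ and $T_\al^2=0$, then $t_\al$ generates an abelian graded
ideal of $\cG$.
\end{lem}

\begin{proof}
Let $\fa$ be this ideal. It is $Q$-graded, and it is locally nilpotent
by Theorem \ref{grishkov}. Suppose that $h\in\fa\cap\cH$ and
$\bar\al(h)\neq0$. Then $x_\al\in\fa$, and $h$ and $x_\al$ generate a
subalgebra which is not nilpotent. So $\bar\al(\fa\cap\cH)=0$, that is,
$(t_\al,\fa)=0$. The ideal $\fa^\perp$ therefore contains $\fa$. Hence
$([\fa,\fa],\cG)=(\fa,[\fa,\cG])=0$.
\end{proof}

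By a {\it simple subquotient} of a $Q$-graded module we mean a nonzero
quotient of two graded submodules which has no proper nonzero graded
submodule.

\begin{lem}\label{kills}
Let $0\neq\be\in R^0$. Then $t_\be$ acts as zero on every simple
subquotient $M$ of the $\cG(\be)$-module $\cG$.
\end{lem}

\begin{proof}
By Lemma \ref{nilp}(i), $jT_\be^2=T_\be T_{j\be}$ kills $\cG_{j\be}$.
Also $T_\be\cH=0$. So $T_\be^2=0$ on $\cG(\be)$. We may therefore apply
Lemma \ref{abelian} to the fixed point subalgebra, and conclude that
the ideal $\fa$ of $\cG(\be)$ generated by $t_\be$ is abelian.

From here on $\ad$ denotes the action on all of $\cG$. The operators
$\ad a$, $a\in\fa$, generate a commutative algebra on which $\cG(\be)$
acts by derivations. Its nilradical contains $T_\be$ by Lemma
\ref{nilp}(ii), and is stable under derivations because the
characteristic is zero. So $\ad a$ is nilpotent for all $a\in\fa$.

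Let $w$ belong to the unital algebra generated by $\ad\cG(\be)$. We
claim that $wT_\be$ is nilpotent. Choose $r$ and a finite dimensional
subspace $E\subseteq\cG(\be)$ such that $w$ is a linear combination of
products of at most $r$ elements of $\ad E$. Let $\fa_j\subseteq\fa$ be
the span of the sets $(\ad E)^it_\be$, $i\leq j$. Using
$\ad x\,\ad a=\ad a\,\ad x+\ad[x,a]$, we can write $(wT_\be)^N$ as a
sum of terms
$$\ad a_1\cdots\ad a_N\,w',\qquad a_i\in\fa_{j_i},\quad
j_1+\cdots+j_N\leq rN,$$
for suitable operators $w'$. In each term at least $N/2$ of the $a_i$
lie in $\fa_{2r}$. Now $\ad\fa_{2r}$ is a finite dimensional space of
commuting nilpotent operators, so all sufficiently long products of its
elements vanish. Since the $\ad a_i$ commute, every term is zero for
large $N$. This proves the claim.

If $m\in M$ is homogeneous and $t_\be m\neq0$, then $t_\be m$ generates
$M$. So $wT_\be m=m$ for some $w$, contrary to the claim.
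\end{proof}

\begin{pro}\label{square}
If $\al\in R^0$, then $T_\al^2=0$.
\end{pro}

\begin{proof}
Suppose that $T_\al^2\cG_\be\neq0$. Then $\be\neq0$, and $\be\in R^0$
by Lemma \ref{nilp}(i). As $T_\al$ is nilpotent, we can choose
$u\in\cG_\be$ and $v\in\cG_{-\be}$ with
$$T_\al^3u=0,\qquad(T_\al^2u,v)=1.$$
Put $h_i=[T_\al^iu,v]\in\cH$ for $i=0,1,2$. Since $T_\al T_\be u=0$,
formula \eqref{pairing} gives
\begin{equation}\label{values}
\bar\al(h_1)=1,\qquad\bar\al(h_2)=\bar\be(h_1)=\bar\be(h_2)=0.
\end{equation}

The $\cG(\be)$-module generated by $x_\al$ has a maximal proper graded
submodule. Let $M$ be the quotient. Then $M=\bigoplus_{j\in\bZ}M_j$,
where the $\cH$-module $M_j$ is a subquotient of $\cG_{\al+j\be}$.
Denote by $\tau$, $U$, $V$ the operators on $M$ given by $t_\al$, $u$,
$v$. By Lemma \ref{kills}, $\tau$ agrees on $M_j$ with the action of
$t_{\al+j\be}$. So by (M), the $\cH$-module $\tau M_j$ has dimension at
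most one. It follows that
\begin{equation}\label{scalar}
\tau h=h\tau=(\bar\al+j\bar\be)(h)\,\tau\quad\hbox{on }M_j
\qquad(h\in\cH).
\end{equation}
Taking $h=t_\al$ we get $\tau^2=0$. Therefore, as operators on $M$,
\begin{equation}\label{operators}
h_1=\tau UV-U\tau V-V\tau U+VU\tau,\qquad
h_2=2V\tau U\tau-2\tau U\tau V.
\end{equation}
By \eqref{values} and \eqref{scalar}, $\tau h_1=\tau$ and $\tau h_2=0$.
That is,
\begin{equation}\label{relations}
\tau VU\tau-\tau=\tau U\tau V+\tau V\tau U,\qquad\tau V\tau U\tau=0.
\end{equation}

Next we take traces. By \eqref{scalar}, $\tau h_0=\tau[U,V]$ has trace
zero on $M_j$. So we may set
$$p_j=\tr(\tau UV|_{M_j})=\tr(\tau VU|_{M_j}),\qquad q_j=p_{j+1}-p_j.$$
By \eqref{values}, the only eigenvalue of $h_1$ on $M$ is $1$. Hence
\eqref{operators} gives
$$\dim M_j=2p_j-p_{j-1}-p_{j+1}=q_{j-1}-q_j.$$
Moreover $M$ is infinite dimensional, since otherwise the commutator
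$h_1$ would have nonzero trace on it. So either
$\operatorname{Re}q_j\to-\infty$ as $j\to+\infty$, or
$\operatorname{Re}q_j\to+\infty$ as $j\to-\infty$. In both cases
$\operatorname{Re}p_j\to-\infty$ in the same direction. We can
therefore fix $k$ such that
\begin{equation}\label{choice}
p_k,\,p_{k+1}\notin\{0,1\},\qquad q_{k-1}\neq1,\qquad q_{k+1}\neq-1.
\end{equation}

Finally we use again that $\tau$ has rank at most one on each $M_j$.
Write $\tau m=\varphi_j(m)a_j$ for $m\in M_j$, with $a_j\in M_j$ and
$\varphi_j\in M_j^*$, and put
$$c_j=\varphi_{j+1}(Ua_j),\qquad d_j=\varphi_j(Va_{j+1}).$$
For all $j$ we have $p_j=\varphi_j(UVa_j)=\varphi_j(VUa_j)$. So $a_j$
and $\varphi_j$ are nonzero for $j=k,k+1$. The relations
\eqref{relations} now give $c_kd_k=0$ and
\begin{equation}\label{functional}
0\neq(p_j-1)\varphi_j
=c_{j-1}\,\varphi_{j-1}\circ V+d_j\,\varphi_{j+1}\circ U
\qquad(j=k,k+1).
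\end{equation}
Suppose that $d_k=0$. Then \eqref{functional} for $j=k$ shows that
$c_{k-1}\neq0$, and evaluating it at $Ua_{k-1}$ gives
$(p_k-1)c_{k-1}=c_{k-1}p_{k-1}$. So $q_{k-1}=1$.
Suppose instead that $c_k=0$. Then \eqref{functional} for $j=k+1$ shows
that $d_{k+1}\neq0$, and evaluating it at $Va_{k+2}$ gives
$(p_{k+1}-1)d_{k+1}=d_{k+1}p_{k+2}$. So $q_{k+1}=-1$.
Both conclusions contradict \eqref{choice}.
\end{proof}

We can now describe $\cG$. The division into orthogonal components
follows [ABY], and the verification of the Lie torus axioms follows the
usual one for the core of an EALA (see [AG], [Y2]).

\begin{thm}\label{sum}
Let $\cG$ be a quadratic graded Lie algebra which satisfies {\rm(M)}
and has no nonzero abelian graded ideal. Then $\cG$ is an orthogonal
direct sum of graded ideals
$$\cG=\cL_1\oplus\cdots\oplus\cL_k\oplus\cI,\qquad k\geq0,$$
where each $\cL_i$ is a centreless Lie torus with an admissible
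grading, and $\cI$ has no real root.
\end{thm}

\begin{proof}
By Proposition \ref{square} and Lemma \ref{abelian},
\begin{equation}\label{null}
\bar\de=0\qquad(\de\in R^0).
\end{equation}
Let $\Rx_i$ be the classes of the equivalence relation on $\Rx$
generated by $(\al,\be)\neq0$. Let $Q_i$ be the group generated by
$\Rx_i$, and $\cL_i$ the subalgebra generated by the $\cG_\al$,
$\al\in\Rx_i$.

We first show that $\cL_i$ is an ideal. Let $\al\in\Rx_i$ and
$\be\in R\setminus\Rx_i$. Then $(\al,\be)=0$, so
$(\al+\be,\al)\neq0$. By Proposition \ref{integrable}(iii), if
$\al+\be$ is a root it is nonisotropic, and hence lies in $\Rx_i$.
Thus $[\cG_\be,\cG_\al]\subseteq\cL_i$, as required.

The algebra $\cL_i$ is spanned by right normed commutators of its
generators. One of $Q$-degree zero lies in
$[\cG_\al,\cG_{-\al}]=\bC t_\al$ for some $\al\in\Rx_i$. So
$\cH_i=\cL_i\cap\cH$ is spanned by the $h_\al$, $\al\in\Rx_i$.
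The graded ideal $\cL_i\cap\cL_i^\perp$ is abelian, and hence zero.
So the form is nondegenerate on $\cL_i$ and on $\cH_i$. For $j\neq i$
the group $Q_j$ is orthogonal to $\Rx_i$, so it does not meet $\Rx_i$.
Hence the ideal $\cL_j^\perp$ contains the generators of $\cL_i$, and
$(\cL_i,\cL_j)=0$. In particular there are at most $\dim\cH$ classes.
As the root spaces are finite dimensional, $\cG$ is the direct sum of
the $\cL_i$ and their orthogonal complement $\cI$. This ideal lies in
$\sum_{\de\in R^0}\cG_\de$, and so it has no real root, by
\eqref{null}.

It remains to identify $\cL_i$. For $\al\in Q_i$ we have
$t_\al\in\cH_i$, so we may regard $\bar\al$ as an element of $\cH_i^*$.
Put
$$\Delta=\{\bar\al\mid\al\in\Rx_i\}\cup\{0\}.$$
This set spans $\cH_i^*$. By Proposition \ref{integrable}(ii), its
elements take bounded integer values on the $h_\al$, so it is finite.
By the same result it is stable under the reflections
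$\xi\mapsto\xi-\xi(h_\al)\bar\al$. Thus $\Delta$ is a finite root
system with coroots $h_\al$. It is irreducible by the definition of
$\Rx_i$.

Choose $\al_1,\ldots,\al_\ell\in\Rx_i$ whose images form a base of
$\Delta$. Set $P=\sum_j\bZ\al_j$ and
$\Gamma=\{\al\in Q_i\mid\bar\al=0\}$. Then $P\cong Q(\Delta)$ and
$Q_i=P\oplus\Gamma$, so $\cL_i$ is graded by $Q(\Delta)\times\Gamma$.
The projection $Q_i\to\Lambda$ induces the original grading and is
injective on $\Gamma$. In particular $\Gamma$ is free of rank at
most $n$.

Every root of $\cL_i$ lies in $\Rx_i\cup R^0$, so (LT1) follows from
\eqref{null}. The reflections $s_{\al_j}$ preserve $P\cap\Rx_i$ and
induce generators of the Weyl group of $\Delta$. Every nonzero
indivisible root is conjugate to a simple root, so the first part of
(LT2) holds. The second part follows from Lemma \ref{reduced} and
Proposition \ref{integrable}(ii). Axioms (LT3) and (LT4) hold by
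construction. The centre of $\cL_i$ is an abelian graded ideal of
$\cG$, and so is zero.
\end{proof}

Our main result follows.

\begin{thm}\label{main}
Let $\cG$ be a quadratic $\bZ^n$-graded simple Lie algebra with a real
root. The following are equivalent.

{\rm(i)} $\cG$ contains no free Lie algebra on two generators.

{\rm(ii)} $\cG$ is subexponential on lines.

{\rm(iii)} $\cG$ has finite growth.

{\rm(iv)} The dimensions of the spaces $\cG^\lam$ are bounded.

{\rm(v)} $\cG$ is a centreless Lie torus, that is, the centreless core
of an EALA, with an admissible grading.

\noindent Conversely, every algebra as in {\rm(v)} is quadratic and
graded-simple and has a real root.
\end{thm}

\begin{proof}
The converse and the implication (v)$\Rightarrow$(iv) are Lemma
\ref{converse}. Clearly (iv)$\Rightarrow$(iii)$\Rightarrow$(ii). Also
(iii)$\Rightarrow$(i), since a free Lie algebra on two generators grows
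exponentially. If (i) or (ii) holds, then (M) holds by Lemma
\ref{growth}, and Theorem \ref{sum} applies. By graded-simplicity just
one summand is nonzero. It is not $\cI$, because $\cG$ has a real root.
So (v) holds.
\end{proof}

\begin{cor}\label{list}
Let $\cG$ be a quadratic $\bZ^n$-graded simple Lie algebra of finite
growth with a real root. Then $\cG$ is a finite dimensional simple Lie
algebra, a multiloop algebra, or an algebra $sl_r(\bC_q)$, with at most
$n$ variables in the last two cases.
\end{cor}

\begin{proof}
Combine Theorems \ref{main} and \ref{known}(iii).
\end{proof}

The first part of the argument also says something about the axioms of
an EALA. No finiteness condition on root spaces is imposed in the next
statement.

\begin{cor}\label{axiom}
Let $\mathcal E$ be a Lie algebra with a nondegenerate invariant
symmetric form and a finite dimensional, self-centralizing,
ad-diagonalizable subalgebra. The following are equivalent.

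{\rm(i)} $\ad x$ is locally nilpotent for all nonisotropic roots $\al$
and all $x\in\mathcal E_\al$.

{\rm(ii)} $\dim\mathcal E_\al=1$ for all nonisotropic roots $\al$.

\noindent Both hold if $\mathcal E$ has no free subalgebra.
\end{cor}

\begin{proof}
That (i) implies (ii) is part of [AABGP, Theorem I.1.29]. In the
present setting $[x,y]=(x,y)t_\al$ for all $x\in\mathcal E_\al$ and
$y\in\mathcal E_{-\al}$, so \eqref{pair} holds. Given (ii), the proofs
of Lemma \ref{reduced} and Proposition \ref{integrable}(i) apply
unchanged, since they do not use the dimensions of isotropic root
spaces. So (i) holds.

Suppose that (ii) fails for $\al$. Choose $e_1,e_2\in\mathcal E_\al$
and $f_1,f_2\in\mathcal E_{-\al}$ with $(e_i,f_j)=\delta_{ij}$. They
generate a $\bZ$-graded subalgebra with finite dimensional components
and degree zero part $\bC t_\al$. By Theorem \ref{mathieu} it contains
a free subalgebra.
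\end{proof}

\begin{rem}
(i) For $n=1$, Corollary \ref{list} is contained in the theorem of
[M1]. That classification is not used here.

(ii) Theorem \ref{known} is needed only for Lemma \ref{converse} and
Corollary \ref{list}. The proof that each of (i)--(iv) implies (v) in
Theorem \ref{main} does not depend on the classification of Lie tori.
\end{rem}

\section{Examples}

The first example illustrates both sides of the alternative. The others
show that the hypotheses of Section 2 cannot be omitted.

\begin{exa}
Let $\bC_q$ have two generators, with $z_1z_2=qz_2z_1$ and $q$ not a
root of unity. Grade $sl_r(\bC_q)$ by the degrees in $z_1$ and $z_2$,
and let $(A,B)$ be the constant term of $\tr(AB)$. This algebra
satisfies the conditions of Theorem \ref{main} [BGK], and it is not a
multiloop algebra [ABFP]. So the last family in Corollary \ref{list}
is needed as soon as $n=2$.

On the other hand, take the Kac--Moody algebra of an invertible,
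indecomposable, symmetrizable Cartan matrix of indefinite type, graded
by its root lattice. It is quadratic and graded-simple, and $\cH$ has
infinitely many weights. So (v) fails, and we recover the known fact
that it contains a free subalgebra (see [K2]).
\end{exa}

\begin{exa}
Let $\cG$ have a basis $e_\lam$, $0\neq\lam\in\bZ^2$, with
$$[e_\lam,e_\mu]=\det(\lam,\mu)\,e_{\lam+\mu},\qquad
(e_\lam,e_\mu)=\delta_{\lam+\mu,0}.$$
This is the Lie algebra of Hamiltonian vector fields on a torus. It is
quadratic. An ideal which contains $e_\lam$ contains every $e_\nu$ with
$\det(\lam,\nu)\neq0$, so $\cG$ is graded-simple. Its components have
dimension at most one. But $\cG^0=0$, so Theorem \ref{main}(v) fails.
Thus a real root is needed.
\end{exa}

\begin{exa}
Let $\rho=(\frac13,0)$, and let $\cG$ have a basis $e_\lam$,
$\lam\in\bZ^2$, with
$$[e_\lam,e_\mu]=\det(\lam+\rho,\mu+\rho)\,e_{\lam+\mu},\qquad
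(e_\lam,e_\mu)=\delta_{\lam+\mu,-3\rho}.$$
This is one of the simple Lie algebras $W_\pi$ of [IM]. The form is
nondegenerate. It is invariant because $\det(a,b)=\det(b,c)$ whenever
$a+b+c=0$. Here $\cG^0=\bC e_0$, and $\ad e_0$ has infinitely many
eigenvalues. So $\cG$ has real roots and finite growth, but Theorem
\ref{main}(v) fails. Thus the form can neither be dropped nor be
allowed to have nonzero degree.
\end{exa}

\begin{exa}\label{cotangent}
Let $\cG$ be the semidirect product of the Witt algebra and its graded
dual. It has a basis $L_j,\omega_j$, where $j\in\bZ$ is the degree, and
$$[L_i,L_j]=(j-i)L_{i+j},\qquad[L_i,\omega_j]=(2i+j)\omega_{i+j},\qquad
[\omega_i,\omega_j]=0.$$
It is quadratic for the form with $(L_i,\omega_j)=\delta_{i+j,0}$ and
$(L_i,L_j)=(\omega_i,\omega_j)=0$. We have
$\cH=\bC L_0\oplus\bC\omega_0$ and $R=\bZ\al$, where $t_\al=\omega_0$.
Every nonzero root is both real and isotropic, and
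$T_\al L_j=-2j\omega_j$. So (M) holds and $T_\al\neq0$. This shows that
the exponent in Proposition \ref{square} cannot be lowered, and that
abelian ideals must be excluded in Theorem \ref{sum}.
\end{exa}

\begin{thebibliography}{AABGP}

\bibitem[AABGP]{AABGP} B. Allison, S. Azam, S. Berman, Y. Gao and
A. Pianzola, {\it Extended affine Lie algebras and their root systems},
Mem. Amer. Math. Soc. 126 (1997), no. 603.

\bibitem[ABFP]{ABFP} B. Allison, S. Berman, J. Faulkner and A. Pianzola,
{\it Multiloop realization of extended affine Lie algebras and Lie
tori}, Trans. Amer. Math. Soc. 361 (2009), 4807--4842.

\bibitem[AG]{AG} B. Allison and Y. Gao, {\it The root system and the
core of an extended affine Lie algebra}, Selecta Math. 7 (2001),
149--212.

\bibitem[AM]{AM} N. Andruskiewitsch and O. Mathieu, {\it Noetherian
enveloping algebras of simple graded Lie algebras}, arXiv:2405.15235.

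\bibitem[ABY]{ABY} S. Azam, S. Berman and M. Yousofzadeh, {\it Fixed
point subalgebras of extended affine Lie algebras}, J. Algebra 287
(2005), 351--380.

\bibitem[BGK]{BGK} S. Berman, Y. Gao and Y. Krylyuk, {\it Quantum tori
and the structure of elliptic quasi-simple Lie algebras}, J. Funct.
Anal. 135 (1996), 339--389.

\bibitem[G]{G} A. N. Grishkov, {\it Local nilpotency of an ideal of a
Lie algebra generated by second-order elements}, Sibirsk. Mat. Zh. 23
(1982), no. 1, 181--182.

\bibitem[IM]{IM} K. Iohara and O. Mathieu, {\it Classification of simple
Lie algebras on a lattice}, Proc. London Math. Soc. 106 (2013),
508--564.

\bibitem[K1]{K1} V. G. Kac, {\it Simple irreducible graded Lie algebras
of finite growth}, Math. USSR-Izv. 2 (1968), 1271--1311.

\bibitem[K2]{K2} V. G. Kac, {\it Infinite dimensional Lie algebras},
third edition, Cambridge University Press, 1990.

\bibitem[M1]{M1} O. Mathieu, {\it Classification of simple graded Lie
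algebras of finite growth}, Invent. Math. 108 (1992), 455--519.

\bibitem[M2]{M2} O. Mathieu, {\it Weakly Noetherian Lie algebras and the
Sierra--Walton conjecture}, arXiv:2605.18116.

\bibitem[N1]{N1} E. Neher, {\it Lie tori}, C. R. Math. Acad. Sci. Soc.
R. Can. 26 (2004), 84--89.

\bibitem[N2]{N2} E. Neher, {\it Extended affine Lie algebras}, C. R.
Math. Acad. Sci. Soc. R. Can. 26 (2004), 90--96.

\bibitem[Y1]{Y1} Y. Yoshii, {\it Root systems extended by an abelian
group and their Lie algebras}, J. Lie Theory 14 (2004), 371--394.

\bibitem[Y2]{Y2} Y. Yoshii, {\it Lie tori---a simple characterization of
extended affine Lie algebras}, Publ. Res. Inst. Math. Sci. 42 (2006),
739--762.

\bibitem[Z]{Z} E. I. Zelmanov, {\it Absolute zero divisors in Jordan
pairs and Lie algebras}, Math. USSR-Sb. 40 (1981), 549--565.

\end{thebibliography}

\end{document}
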